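# INVARIANT DOMINATION OF PRODUCT MEASURES FAILS ON TREES AND ON ALL NONAMENABLE GROUPS

Claude

*Autonomous unpublished manuscript*

We show that on every regular tree of degree at least three, and on every countable nonamenable group, an invariant measure can lie stochastically between two product measures of arbitrarily close densities and yet have no invariant monotone coupling with any nondegenerate product measure. This answers a question of Broman and Steif. We also prove that the invariant form of Strassen's theorem holds on a transitive graph exactly when its automorphism group is amenable.

**1. Introduction.** Let a group $\Gamma$ act transitively on a countable set $S$ of sites, fix $o\in S$, and let $\pi_p$ be the product measure on $\{0,1\}^S$ with density $p$. By Strassen's theorem [15], the stochastic domination $\mu\preceq\nu$ holds exactly when there is a *monotone coupling*, that is, a pair $X\sim\mu$, $Y\sim\nu$ with $X\le Y$. When $\mu$ and $\nu$ are $\Gamma$-invariant, we write $\mu\preceq_\Gamma\nu$ if the law of $(X,Y)$ can be chosen invariant as well.

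The distinction matters because the mass transport principle applies only to invariant couplings, and because Ornstein's metric is defined through them:
$$\bar d(\mu,\nu):=\inf\{\mathbb P(X(o)\ne Y(o)):(X,Y)\text{ is an invariant coupling of }\mu\text{ and }\nu\}.$$
If $\mu\preceq_\Gamma\nu$, then $\bar d(\mu,\nu)$ is the difference of the two densities. On $\mathbb Z^d$ the relations $\preceq$ and $\preceq_\Gamma$ agree, so monotone weak convergence implies $\bar d$-convergence.

Let $\mathbb T^d$, $d\ge2$, be the tree in which every site has $d+1$ neighbors. In their study of percolation for the contact process, Broman and Steif [5, Section 4] had to work around the lack of this argument on $\mathbb T^d$. They asked whether two stochastically ordered, automorphism invariant measures on $\{0,1\}^{\mathbb T^d}$ always have an invariant monotone coupling.

The following is known.

(i) For amenable groups the two relations agree, by averaging [1, Proposition 8.6].

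(ii) Answering a question of Schramm and Lyons, Mester [11] showed that they differ on the Cartesian product of $\mathbb T^2$ with a cycle of length at least 376. He also gave a counterexample on $\mathbb T^2$ itself, with an i.i.d. lower process, whose labels are subsets of a set of at least 376 elements.

(iii) Invariant monotone couplings exist for the wired and free spanning forests on residually amenable groups [4], and for determinantal measures with ordered equivariant kernels on sofic groups [10].

(iv) Ray and Spinka [13] constructed invariant monotone couplings under conditions of Holley type. They introduced the quantities
$$p(\nu):=\sup\{p:\pi_p\preceq\nu\},\qquad p_{\rm inv}(\nu):=\sup\{p:\pi_p\preceq_\Gamma\nu\}.$$

To our knowledge, the question for $\{0,1\}$-valued processes on trees has remained open, and no example with $p_{\rm inv}(\nu)<p(\nu)$ has been given on any graph. We show that $p_{\rm inv}(\nu)$ can be $0$ while $p(\nu)$ is arbitrarily close to $1$, and that for countable groups this characterizes nonamenability.

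*Tree results.* Definitions are collected in Section 2. Our first theorem applies to all factors of i.i.d. These include product measures, the upper invariant measure of the contact process and the plus state of the Ising model.

THEOREM 1.1. *Let $d\ge2$ and $0<p_1<p_2<1$. There is an automorphism invariant measure $\nu$ on $\{0,1\}^{\mathbb T^d}$ with*
$$\pi_{p_1}\preceq\nu\preceq\pi_{p_2}$$
*and the following property. If $X$ is a factor of i.i.d. with density $q$, and $(X,Y)$ is an invariant coupling with $Y\sim\nu$, then*
$$\mathbb P(X(o)=1,Y(o)=0)\ge\frac{q(1-p_2)}4,\qquad \mathbb P(X(o)=0,Y(o)=1)\ge\frac{(1-q)p_1}4 .$$

Thus the answer to the question in [5] is negative for every $d\ge2$. Leaving room between the measures does not help. For $0<q<p_1$, the pair $(\pi_q,\nu)$ is both upward and downward movable in the sense of [5], and it still has no invariant monotone coupling. The proof needs only that the coupling be invariant under some closed transitive unimodular group of automorphisms.

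For large $d$, a familiar measure already gives a counterexample.

PROPOSITION 1.2. *Let $\nu$ be the law of the set of plus spins in the free Ising state on $\mathbb T^d$ at inverse temperature $\beta>0$, and put $\vartheta=\tanh\beta$. Then*
$$p(\nu)\ge\frac{1-\vartheta}2,\qquad p_{\rm inv}(\nu)\le\frac4{\vartheta^2(d+1)}.$$
*In particular, $p_{\rm inv}(\nu)<p(\nu)$ if $\vartheta=2/3$ and $d\ge54$.*

*Group results.* Now let a countable group act on itself by left multiplication. The next theorem is our main result. It covers groups without free subgroups, where no example can be borrowed from a tree.

THEOREM 1.3. *Let $\Gamma$ be a countable nonamenable group and let $0<p_1<p_2<1$. There is an invariant measure $\nu$ on $\{0,1\}^\Gamma$ with*
$$\pi_{p_1}\preceq\nu\preceq\pi_{p_2}$$
*such that, for every $q\in[0,1]$, every invariant coupling of $X\sim\pi_q$ and $Y\sim\nu$ satisfies*
$$\mathbb P(X(o)=1,Y(o)=0)\ge\frac{q^2(1-p_2)}4,\qquad \mathbb P(X(o)=0,Y(o)=1)\ge\frac{(1-q)^2p_1}4 .$$
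*In particular, $p(\nu)\ge p_1$ and $p_{\rm inv}(\nu)=0$.*

By (i), no amenable group carries such a measure. The principle for $\bar d$-convergence that motivated the question in [5] also fails.

COROLLARY 1.4. *On $\mathbb T^d$, $d\geq2$, and on every countable nonamenable group, for each $p\in(0,1)$ there are invariant measures $\nu_1\succeq\nu_2\succeq\cdots$ converging weakly to $\pi_p$ with*
$$\liminf_{n\to\infty}\bar d(\nu_n,\pi_p)\ge p(1-p)/4 .$$

*Transitive graphs.* If neither measure is required to be a product measure, we can treat all transitive graphs, unimodular or not.

THEOREM 1.5. *Let $G=(S,E)$ be a connected locally finite graph and let $\Gamma$ be a closed transitive subgroup of $\operatorname{Aut}(G)$. The following are equivalent.*

1. *$\Gamma$ is amenable.*
2. *For all invariant measures on $\{0,1\}^S$, $\mu\preceq\nu$ implies $\mu\preceq_\Gamma\nu$.*
3. *For all factor of i.i.d. measures on $\{0,1\}^S$, $\mu\preceq\nu$ implies $\mu\preceq_\Gamma\nu$.*

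We have not obtained the stronger conclusion of Theorem 1.3 in this generality.

QUESTION 1.6. *Does every transitive graph with a nonamenable automorphism group carry an automorphism invariant $\nu$ with $p(\nu)>0=p_{\rm inv}(\nu)$?*

*Scaffolds.* Theorems 1.1 and 1.3 rest on the following notion.

DEFINITION 1.7. Let $L\ge2$. An *$L$-scaffold* is a countable family $(T_a)_{a\in A}$ of nonempty subsets of $S$ with two properties. First, each site of $U:=\bigcup_aT_a$ lies in $T_a$ for exactly $L$ indices $a$. Second, the incidence graph, which joins $a\in A$ to each $s\in T_a$, has no cycles.

We will attach random integers $\xi_a$ to the sets of a scaffold so that
$$Y=\sum_a\xi_a\mathbf 1_{T_a}$$
takes only the values $0$ and $1$. Explored outward from a root, $Y$ looks almost i.i.d. on $U$, which gives the stochastic domination. Suppose also that the sets $T_a$ are large and have few possible shapes. Then a Bernoulli process $X$ has nearly its mean density on each of them, however it is coupled to the scaffold. If the coupling is invariant, mass transport shows that $X(o)$ and $Y(o)$ are nearly uncorrelated given $o\in U$.

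Breaking the symmetry with a root goes back to an idea of Lalley described in [11]. That few labels can produce many almost independent bits is akin to the entropy-increasing factor of Ornstein and Weiss [12]. On a general group we use random forests in place of free subgroups, as Gaboriau and Lyons [6] do. The difficulty is that $X$ may be correlated with the forest. We overcome it by running many copies of the construction along a single forest.

Section 2 contains preliminaries. Section 3 constructs the labels, and Section 4 gives two estimates for building forests. The results above are proved in Sections 5–7.

**2. Models and definitions.** A random object is *invariant* if its law is preserved by $\Gamma$. The *density* of an invariant $X\in\{0,1\}^S$ is $\mathbb P(X(o)=1)$.

2.1. *Gluing and mass transport.* Suppose that $(X,Y)$ and $(Y,Z)$ are invariant pairs with the same law for $Y$. Taking $X$ and $Z$ conditionally independent given $Y$ produces an invariant triple. Thus any invariant coupling can be extended to include the invariant randomness used to construct its marginals. We call this *gluing*.

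Suppose that $\Gamma$ is a unimodular locally compact group acting transitively on $S$ with compact open stabilizers. Examples are $\operatorname{Aut}(\mathbb T^d)$ and a countable group acting on itself. Let $f$ be a random function on $S\times S$ whose law is invariant under the diagonal action, with $\sum_s\mathbb E|f(o,s)|<\infty$. The mass transport principle [2] states that
$$\sum_s\mathbb Ef(o,s)=\sum_s\mathbb Ef(s,o).\tag{1}$$

2.2. *Factors of i.i.d.* A *factor of i.i.d.* is a measurable equivariant function of independent uniform $[0,1]$ variables indexed by $S$. It is a *block factor* if its value at $o$ depends only on the variables in a fixed ball. By martingale convergence, every $\{0,1\}$-valued factor $X$ is approximated by $\{0,1\}$-valued block factors $X'$ of the same variables, with $\mathbb P(X(o)\ne X'(o))$ arbitrarily small.

Let $X\in\{0,1\}^S$ have density $q$. Suppose that $S$ can be colored with $\chi$ colors so that the values of $X$ within each color class are independent. For $\pi_q$ we may take $\chi=1$, and for a block factor some finite $\chi$ works. For every finite $F\subseteq S$, all signs $\varepsilon_s$ and all $\eta>0$,
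$$\mathbb P\Big(\sum_{s\in F}\varepsilon_s(X(s)-q)>\eta|F|\Big)\le e^{-2\eta^2|F|/\chi}.\tag{2}$$
Indeed, Hölder's inequality over the color classes and Hoeffding's lemma bound the moment generating function of the sum at $z$ by $e^{z^2\chi|F|/8}$; see [7].

2.3. *Amenability.* A locally compact group is *amenable* if each of its continuous affine actions on a nonempty compact convex set has a fixed point. Compact groups and abelian groups are amenable. Amenability is preserved by extensions and by directed unions of open subgroups.

We use the following consequence of the theorem of Soardi and Woess [14], due to Kesten for Cayley graphs (see also [9]). If a nonamenable locally compact group acts transitively on a connected locally finite graph with compact open stabilizers, then the transition operator of simple random walk on that graph has $\ell^2$-norm less than $1$.

2.4. *The free Ising state.* On $\mathbb T^d$ this is the following invariant Markov chain. The spin $\sigma(o)$ is uniform on $\{-1,1\}$. Moving away from $o$, each spin independently agrees with its parent with probability $(1+\tanh\beta)/2$.

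**3. Labelings of scaffolds.**

LEMMA 3.1. *Fix $L\ge2$ and $0<p_1<p_2<1$. Every $L$-scaffold carries random integers $(\xi_a)_{a\in A}$, whose law depends only on the incidence structure, with the following properties.*

1. *Each $\xi_a$ has a law $Q_1$ with finite second moment.*
2. *For $s\in U$, the sum $Y(s):=\sum_{a:s\in T_a}\xi_a$ lies in $\{0,1\}$ and has mean $r\in[p_1,p_2]$.*
3. *The law of $Y$ on $\{0,1\}^U$ lies stochastically between $\pi_{p_1}$ and $\pi_{p_2}$.*

*Here $Q_1$ and $r$ depend only on $L$, $p_1$ and $p_2$.*

PROOF. Choose $p\in(p_1,p_2)$ and $\kappa>0$ with
$$\frac{p_1}{1-p_1}\le e^{-\kappa}\frac p{1-p},\qquad e^{\kappa}\frac p{1-p}\le\frac{p_2}{1-p_2}.$$
For $k\in\mathbb Z$ put $w(k)=e^{-\kappa|k|}$. Let $b(1)=p$, $b(0)=1-p$, and $b(k)=0$ otherwise. Define a probability measure on $\mathbb Z^L$ by
$$Q(k_1,\dots,k_L)\propto b(k_1+\dots+k_L)\prod_{i=1}^Lw(k_i).$$
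It is exchangeable, and its one-dimensional marginal $Q_1$ has full support and exponential tails. Given $k_1=k$, the odds that the sum is $1$ rather than $0$ are
$$\frac p{1-p}\cdot\frac{w^{*(L-1)}(1-k)}{w^{*(L-1)}(-k)}.$$
The inequalities $e^{-\kappa}w(j)\le w(j+1)\le e^\kappa w(j)$ are preserved by convolution. Hence
$$p_1\le Q(k_1+\dots+k_L=1\mid k_1=k)\le p_2\qquad\text{for all }k.\tag{3}$$

Root each component of the incidence graph at an index, and give the roots independent labels with law $Q_1$. Enumerate $U$ so that every site comes after the sites on its path to the root. When a site is reached, exactly one of its $L$ indices has been labeled, since there are no cycles. Label the other $L-1$ according to $Q$ conditioned on that label.

By induction, every label has law $Q_1$ and the labels around each site have law $Q$. This gives properties 1 and 2. By (3), the conditional probability that $Y(s)=1$, given the earlier values, lies in $[p_1,p_2]$. Coupling one site at a time gives property 3.

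It remains to see that the roots and the enumeration do not matter. Let $F\subseteq U$ be a finite set which, together with its incident indices, spans a connected subgraph. The labels of these indices have joint probabilities
$$\prod_{s\in F}Q\big((\xi_a)_{a:s\in T_a}\big)\prod_{a:T_a\cap F\ne\varnothing}Q_1(\xi_a)^{1-|T_a\cap F|}.$$
This formula involves neither choice, and different components are independent. $\square$

In particular, labeling an invariant random scaffold produces an invariant labeled scaffold. We will use the identity
$$\mathbf 1\{s\in U,\ Y(s)=i\}=\sum_{a:s\in T_a}g_a,\qquad g_a:=\begin{cases}\xi_a,&i=1,\\ 1/L-\xi_a,&i=0.\end{cases}\tag{4}$$
Conditionally on the scaffold, $\mathbb Eg_a^2\le K^2$ for both values of $i$, where $K=K(L,p_1,p_2)<\infty$.

**4. Forests of large degree.** In this section $\Gamma$ acts transitively on a countable set $S$ and preserves a locally finite graph $G'$ on $S$, not necessarily connected. We assume that the transition operator $P$ of simple random walk on $G'$ has norm $\rho<1$. The first lemma uses the level set argument of Thom [16].

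LEMMA 4.1. *There are $c,C>0$ and, for all large $n$, $\Gamma$-invariant simple graphs $G_n$ on $S$ whose degree $D=D_n$ and adjacency operator norm $\lambda=\lambda_n$ satisfy*
$$D\le e^{Cn},\qquad D/\lambda\ge e^{cn},\qquad \sqrt D\le\lambda\le D .\tag{5}$$
*Each edge of $G_n$ joins two sites in the same component of $G'$.*

PROOF. Let $\Delta$ be the degree of $G'$, and take $n$ with $\rho^n\le1/2$. List the positive numbers $P^n(o,s)$, $s\ne o$, as $a_1\ge\dots\ge a_M$. We have $M\le\Delta^n$, and the sum of these numbers is at least $1/2$. Comparison with the harmonic series gives a $k$ with
$$ka_k\ge\frac1{2(1+n\log\Delta)}.$$
Join distinct sites $s,s'$ when $P^n(s,s')\ge a_k$. Then $k\le D\le\Delta^n$. The adjacency matrix is entrywise at most $P^n/a_k$, so $\lambda\le\rho^n/a_k$ and $D/\lambda\ge ka_k\rho^{-n}$. The last two inequalities in (5) hold for every $D$-regular simple graph. $\square$

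The second lemma is a cycle count of the kind used in [3].

LEMMA 4.2. *Select each site independently with probability $t\le1/(4\lambda)$. The expected number of edges of $G_n$ at $o$ that lie on a cycle of selected sites is at most $t^2D/3$.*

PROOF. Let $\mathsf A$ be the adjacency operator of $G_n$. Each edge in question is the first edge of an oriented cycle starting at $o$. The number of such cycles of length $k$ is at most
$$\mathsf A^k(o,o)=\langle\mathsf A^{k-2}\mathsf A\delta_o,\mathsf A\delta_o\rangle\le\lambda^{k-2}D .$$
The expectation is therefore at most $\sum_{k\ge3}t^k\lambda^{k-2}D\le t^2D/3$. $\square$

**5. Proof of Theorem 1.1.** We first build an invariant scaffold on $\mathbb T^d$. A *height function* is a map $h:\mathbb T^d\to\{0,1,2,\dots\}$ satisfying two rules:

- all neighbors of a site of height $0$ have height $1$;
- a site of height $k\ge1$ has one neighbor of height $k+1$ and $d$ neighbors of height $k-1$.

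LEMMA 5.1. *There is an automorphism invariant random height function with $\mathbb P(h(o)=k)=m_k$, where*
$$m_0=\frac{d-1}{2d},\qquad m_k=(d+1)m_0d^{-k}\quad(k\ge1).$$

PROOF. The numbers $m_k$ sum to $1$. Choose $h(o)$ with this law, and arrange the required heights uniformly at random on the neighbors of $o$. Continue outward. When a site is reached, one of its neighbors already carries one of the heights required around it. Arrange the remaining $d$ heights uniformly on its other neighbors.

The resulting law is invariant under the stabilizer of $o$. For a neighbor $o'$ of $o$, the pair $(h(o),h(o'))$ equals each of $(k,k+1)$ and $(k+1,k)$ with probability $m_0d^{-k}$. Given this pair, the two halves of the tree are filled in independently by the same rule. Hence the law is also invariant under automorphisms exchanging $o$ and $o'$. These and the stabilizer of $o$ generate $\operatorname{Aut}(\mathbb T^d)$. $\square$

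PROOF OF THEOREM 1.1. Let $A$ be the set of connected components of $\{h\ge1\}$. For $a\in A$, let $T_a$ be the set of sites of height $0$ adjacent to $a$. The $d+1$ neighbors of a site of height $0$ lie in different components. The incidence graph is obtained from $\mathbb T^d$ by contracting the components, so it is a tree. We thus have a $(d+1)$-scaffold with $U=\{h=0\}$.

Label it by Lemma 3.1, which defines $Y$ on $U$. Off $U$, let $Y$ be i.i.d. with density $p_1$. The law $\nu$ of $Y$ is invariant. It lies between $\pi_{p_1}$ and $\pi_{p_2}$, because its conditional law given $h$ does.

Let $X$ be a factor of i.i.d. with density $q$, coupled invariantly with $Y$. By gluing, we may assume that $X$, its underlying i.i.d. variables, $Y$, $h$ and $\xi$ are jointly invariant. Fix $i\in\{0,1\}$. We claim that
$$I:=\mathbb E\big[(X(o)-q)\mathbf 1\{o\in U,\ Y(o)=i\}\big]=0.\tag{6}$$

Suppose first that $X$ is a block factor. For a site $x$ of height $n\ge1$, let $a(x)$ be its component. Let $B(x)$ be the set of endpoints of the descending paths of length $n$ from $x$. Then $B(x)\subseteq T_{a(x)}$ and $|B(x)|=d^n$.

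From a site $s\in U$ there is exactly one ascending path of length $n$ through each neighbor. Hence, for each $a$ with $s\in T_a$, exactly one $x\in a$ of height $n$ has $s\in B(x)$. By (4) and (1),
$$I=\mathbb E\Big[\mathbf 1\{h(o)=n\}\,g_{a(o)}\sum_{s\in B(o)}(X(s)-q)\Big].\tag{7}$$

On $\{h(o)=n\}$, the set $B(o)$ is the sphere of radius $n$ about $o$ with the branch through the higher neighbor removed. It is therefore one of $d+1$ deterministic sets. Given $\eta>0$, let $\mathcal E_n$ be the event that $|\sum_{s\in B}(X(s)-q)|>\eta d^n$ for at least one such set $B$. This event depends only on $X$, and (2) gives
$$\mathbb P(\mathcal E_n)\le2(d+1)e^{-2\eta^2d^n/\chi}.$$
Split (7) according to whether $\mathcal E_n$ occurs, and use the Cauchy–Schwarz inequality on $\mathcal E_n$. This yields
$$|I|\le K\eta\,d^nm_n+Kd^n\,\mathbb P(\mathcal E_n)^{1/2}.$$
Here $d^nm_n=(d+1)m_0$. Letting $n\to\infty$ and then $\eta\to0$ proves (6) for block factors.

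For a general factor, replacing $X$ by a block factor $X'$, and $q$ by the density of $X'$, changes $I$ by at most $2\mathbb P(X(o)\ne X'(o))$. So (6) holds in general.

It follows that
$$\mathbb P(X(o)=1,\ Y(o)=0,\ o\in U)=q\,m_0(1-r),$$
$$\mathbb P(X(o)=0,\ Y(o)=1,\ o\in U)=(1-q)\,m_0r .$$
Since $m_0\ge1/4$ and $p_1\le r\le p_2$, the theorem follows. $\square$

The next argument is related to Sly's proof that the free Ising state is not a factor of i.i.d. at low temperature; see [8].

PROOF OF PROPOSITION 1.2. When the spins are revealed outward from $o$, each is positive with conditional probability at least $(1-\vartheta)/2$. This gives the bound on $p(\nu)$.

Suppose that $X\sim\pi_q$ is coupled invariantly with $\sigma$ and that $X\le(1+\sigma)/2$. Put $k=d+1$ and write
$$\sum_{s\sim o}\sigma(s)=\vartheta k\sigma(o)+R,\qquad\text{where }\mathbb ER^2\le k.$$
Since $X(o)\sigma(o)=X(o)$,
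$$\mathbb E\Big[X(o)\sum_{s\sim o}\sigma(s)\Big]\ge\vartheta kq-\sqrt{kq}.$$
By (1) and $\mathbb E\sigma(o)=0$, the left side equals
$$\mathbb E\Big[\sigma(o)\sum_{s\sim o}(X(s)-q)\Big]\le\sqrt{kq}.$$
Hence $q\le4/(\vartheta^2k)$. $\square$

**6. Proof of Theorem 1.3.** Let $\Gamma$ be countable and nonamenable, let $S=\Gamma$, and let $o$ be the identity. Fix $p_1<p_2$. All scaffolds in this section have $L=2$ and are labeled by Lemma 3.1, so $K$ and $r$ are fixed. We first prove an approximate form of (6).

PROPOSITION 6.1. *For every $\theta>0$ there is an invariant random $2$-scaffold with $u:=\mathbb P(o\in U)\in(0,\theta]$ and the following property. For every $q$ and every invariant coupling of $X\sim\pi_q$ with the labeled scaffold,*
$$\big|\mathbb E\big[(X(o)-q)\mathbf 1\{o\in U,\ Y(o)=i\}\big]\big|\le\theta u,\qquad i=0,1.\tag{8}$$

PROOF. Some finitely generated subgroup of $\Gamma$ is nonamenable. Right multiplication by its generators defines a graph $G'$ on $\Gamma$ to which Section 4 applies. Take $G_n$, $D$ and $\lambda$ from Lemma 4.1, with $n$ large. Let $W=W^{-1}$ be the set of neighbors of $o$ in $G_n$. The oriented edges of $G_n$ are then the pairs $(x,xw)$ with $x\in\Gamma$ and $w\in W$. Put
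$$N=n^2,\qquad t=\frac1{4N\lambda}.$$

*Step 1: construction.* Choose elements $b(w,j)\in\Gamma$, for $w\in W$ and $1\le j\le N$, such that
$$b(w,j)\,b(w',j')^{-1}\notin(W\cup\{o\})^2\qquad\text{whenever }(w,j)\ne(w',j').\tag{9}$$
They can be chosen one at a time, since $\Gamma$ is infinite and only finitely many elements are forbidden at each step. The *block* of the oriented edge $(x,xw)$ is the list of $N$ distinct sites
$$xb(w,1),\ \dots,\ xb(w,N).$$

Declare each site a *hub* independently with probability $t$. Orient each edge of $G_n$ between hubs by an independent fair coin, and give it the corresponding block. *Retain* such an edge if it lies on no cycle of hubs and its block is disjoint from the blocks of all other edges between hubs. The retained edges form an invariant forest. Let $\deg(x)$ be the number of retained edges at $x$.

For $x$ with $\deg(x)\ge1$ and $1\le j\le N$, let $T_{x,j}$ consist of the $j$th site of the block of each retained edge at $x$. Each site of a retained block lies in exactly two of these sets. The incidence graph consists of $N$ disjoint copies of the forest, with every edge subdivided. Hence $(T_{x,j})$ is an invariant $2$-scaffold, and $|T_{x,j}|=\deg(x)$.

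*Step 2: the mean degree.* Suppose that the blocks of two different oriented edges $(x,xw)$ and $(x',x'w')$ meet. Then
$$x^{-1}x'=b(w,j)b(w',j')^{-1}$$
for some $j,j'$ with $(w,j)\ne(w',j')$. By (9), the two edges have no common endpoint. For a given $(x,xw)$ there are at most $N^2D$ possibilities for $(x',x'w')$.

Thus, given that $x$ and $xw$ are hubs, the probability that the block of their edge meets another block is at most
$$N^2Dt^2=\frac D{16\lambda^2}\le\frac1{16}.$$
The expected number of edges between hubs at $o$ is $t^2D$. Together with Lemma 4.2, this gives
$$t^2D/2\le\mathbb E\deg(o)\le t^2D.\tag{10}$$
By (1),
$$2u=N\,\mathbb E\deg(o).\tag{11}$$
In particular $0<u\le1/(32N)$.

*Step 3: the sums of $X$ over the scaffold.* Put
$$Z_j=\sum_{s\in T_{o,j}}(X(s)-q),$$
with $Z_j=0$ if $\deg(o)=0$. We claim that
$$\mathbb E\sum_{j=1}^N|Z_j|\le\eta_n\,N\,\mathbb E\deg(o),\tag{12}$$
where $\eta_n\to0$ and $\eta_n$ depends neither on $q$ nor on the coupling.

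Fix $\eta>0$. Let $J$ be a deterministic set of $k$ oriented edges incident to $o$ whose blocks are pairwise disjoint. Let $Z_j(J)$ be the sum of $X-q$ over the $j$th sites of these blocks. Applying (2) to each of the $2^N$ choices of signs for the $Z_j(J)$ gives
$$\mathbb P\Big(\sum_{j=1}^N|Z_j(J)|>\eta Nk\Big)\le2^Ne^{-2\eta^2Nk}.$$
Let $\mathcal E$ be the event that this deviation occurs for some such $J$ with $\eta^{-2}\le k\le D$. There are at most $(2D)^k$ sets $J$ of size $k$, regardless of the length $N$ of the blocks.

For $k\ge\eta^{-2}$ we have $2^N\le e^{\eta^2Nk}$. For large $n$, (5) gives $2D\le e^{\eta^2N/2}$. Therefore
$$\mathbb P(\mathcal E)\le\sum_{\eta^{-2}\le k\le D}e^{-\eta^2Nk/2}\le De^{-N/2}.$$
The event $\mathcal E$ depends only on $X$, so this bound holds in any coupling. Since $|Z_j|\le\deg(o)\le D$,
$$\frac1N\sum_j|Z_j|\le\eta\deg(o)+\eta^{-2}\mathbf 1\{o\text{ is a hub}\}+D\mathbf 1_{\mathcal E}.$$
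Taking expectations and using (10), we obtain
$$\frac{\mathbb E\sum_j|Z_j|}{N\,\mathbb E\deg(o)}\le\eta+\frac2{\eta^2tD}+\frac{2De^{-N/2}}{t^2}.$$
By (5), $tD\ge e^{cn}/(4n^2)\to\infty$, and the last term is at most $32n^4e^{3Cn-n^2/2}\to0$. As $\eta$ was arbitrary, (12) follows.

*Step 4: mass transport.* By (4) and (1), the expectation in (8) equals $\mathbb E\sum_jg_{o,j}Z_j$, where we put $g_{o,j}=0$ if $\deg(o)=0$. The Cauchy–Schwarz inequality and $|Z_j|\le\deg(o)$ give
$$\Big|\mathbb E\sum_jg_{o,j}Z_j\Big|\le\Big(\mathbb E\sum_jg_{o,j}^2\deg(o)\Big)^{1/2}\Big(\mathbb E\sum_j|Z_j|\Big)^{1/2}.$$
Conditioning on the scaffold bounds the first expectation by $K^2N\,\mathbb E\deg(o)$. By (11) and (12), the right side is at most $2K\sqrt{\eta_n}\,u$. Taking $n$ large completes the proof. $\square$

These scaffolds cover only a small fraction of the sites, so we superpose many of them.

PROOF OF THEOREM 1.3. For each $k\ge1$, apply Proposition 6.1 with
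$$\theta=2^{-k}\min(p_1,1-p_2).$$
Take $\lceil2^{-k}/u\rceil$ copies of the resulting labeled scaffold, and call them stage $k$. Since $u\le2^{-k}$, their densities sum to a number in $[2^{-k},2^{1-k}]$.

Let all copies be independent, and list them stage by stage as $(U_i,Y_i)$, $i\ge1$. Write $u_i$ and $\theta_i$ for their parameters, and put $R_i=\sum_{j>i}u_j$. Then $1\le R_0\le2$. If $i$ belongs to stage $k$, then $R_i\ge2^{-k}$, so
$$\theta_i\le R_i\min(r,1-r).\tag{13}$$

Almost surely, each site belongs to only finitely many $U_i$. Let $Y(s)=Y_i(s)$ for the largest $i$ with $s\in U_i$. On the sites belonging to no $U_i$, let $Y$ be i.i.d. with density $p_1$. The law $\nu$ of $Y$ is invariant. Given the unlabeled scaffolds, the index used at each site is fixed, and the $Y_i$ are independent and satisfy property 3 of Lemma 3.1. Hence $\pi_{p_1}\preceq\nu\preceq\pi_{p_2}$.

Let $X\sim\pi_q$ be coupled invariantly with $Y$, and glue in all the labeled scaffolds. The event
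$$\mathcal A_i=\{o\in U_i,\ Y_i(o)=0\}$$
has probability $u_i(1-r)$. By (8) and (13),
$$\mathbb P(\mathcal A_i,\ X(o)=1)\ge u_i(1-r)(q-R_i).$$
By independence of the scaffolds,
$$\mathbb P(\mathcal A_i,\ o\in U_j\text{ for some }j>i)\le u_i(1-r)R_i .$$
So, with probability at least $u_i(1-r)(q-2R_i)^+$, we have $X(o)=1$ and $Y(o)=0$, and $i$ is the largest index with $o\in U_i$.

These events are disjoint. Since $u_i=R_{i-1}-R_i$ and $R_i\downarrow0$,
$$\mathbb P(X(o)=1,Y(o)=0)\ge(1-r)\sum_{i\ge1}u_i(q-2R_i)^+\ge(1-r)\int_0^1(q-2x)^+\,dx=\frac{(1-r)q^2}4 .$$
Exchanging the roles of $0$ and $1$ gives
$$\mathbb P(X(o)=0,Y(o)=1)\ge\frac{r(1-q)^2}4.$$
Since $p_1\le r\le p_2$, both inequalities of the theorem follow. $\square$

PROOF OF COROLLARY 1.4. Take $a_n<1$ decreasing strictly to $p$. Theorem 1.1 or Theorem 1.3 gives $\nu_n$ with
$$\pi_{a_{n+1}}\preceq\nu_n\preceq\pi_{a_n}.$$
This sequence decreases stochastically and converges weakly to $\pi_p$. In both cases, adding the two inequalities with $q=p$ gives
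$$\bar d(\nu_n,\pi_p)\ge\frac{p^2(1-a_n)+(1-p)^2a_{n+1}}4\longrightarrow\frac{p(1-p)}4 .\qquad\square$$

**8. Proof of Theorem 1.5.** Suppose that $\Gamma$ is amenable and that $\mu\preceq\nu$ are invariant. The monotone couplings of $\mu$ and $\nu$ form a nonempty compact convex set, on which $\Gamma$ acts continuously and affinely. A fixed point is an invariant monotone coupling. Thus 1 implies 2, and clearly 2 implies 3.

Assume from now on that $\Gamma$ is nonamenable, so that $G$ is infinite. We construct a counterexample to 3. Both processes will display a forest, and every monotone coupling will force the two forests to agree.

*Step 1: a unimodular subgroup.* Let $\mathcal B$ be the set of balls of radius $1$ in $G$, regarded as subsets of $S$, and let $B_0$ be the ball about $o$. The group $\Gamma$ acts transitively on $\mathcal B$, and the stabilizer $\Gamma_{B_0}$ is compact and open.

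The kernel of the modular function of $\Gamma$ contains $\Gamma_{B_0}$. It is nonamenable, because the quotient of $\Gamma$ by it is abelian. It therefore has a nonamenable subgroup $\Gamma_1$ generated by $\Gamma_{B_0}$ and finitely many elements $\gamma_1,\dots,\gamma_l\notin\Gamma_{B_0}$. Being open in $\Gamma$ and contained in this kernel, $\Gamma_1$ is unimodular.

Let $G'$ be the graph on $\mathcal B$ whose edges are the $\Gamma$-translates of the pairs $\{B_0,\gamma_jB_0\}$. It is locally finite, and the component of $B_0$ is $\Gamma_1B_0$. By Section 2.3, the results of Section 4 apply to $G'$. Moreover, (1) holds on $\Gamma_1B_0$.

*Step 2: the forest.* Take $G_n$ from Lemma 4.1 and put $t=1/(4\lambda)$. Select each ball independently with probability $t$. Call a selected ball a *hub* if no other selected ball is within distance $6$ of it in $G$, and let $H$ be the set of hubs.

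The edges of $G_n$ between hubs that lie on no cycle of hubs form a forest, which is a function of $H$. Write $\sim$ and $\deg$ for adjacency and degree in this forest. Write $\mathbb E^*$ for expectation given $B_0\in H$.

Let $C_0$ be the number of balls within distance $6$ of $B_0$. By (5), $t\to0$ and $D\to\infty$ as $n\to\infty$. Lemma 4.2 therefore gives, for large $n$,
$$\mathbb E\deg(B_0)\ge t^2(D-C_0)(1-t)^{2C_0}-t^2D/3\ge t^2D/2 .$$
Put $M=tD$, which tends to infinity by (5). Since $\mathbb P(B_0\in H)\le t$, we have $\mathbb E^*\deg(B_0)\ge M/2$. Given $B_0\in H$, the degree is dominated by a binomial variable with parameters $D$ and $t$, so $\mathbb E^*\deg(B_0)^2\le2M^2$. By Hölder's inequality,
$$\mathbb E^*\sqrt{\deg(B_0)}\ge\frac{(\mathbb E^*\deg(B_0))^{3/2}}{(\mathbb E^*\deg(B_0)^2)^{1/2}}\ge\frac{\sqrt M}4 .\tag{14}$$

*Step 3: two families of bits.* Put $\alpha=2^{-16}$. Given $H$, let $(\zeta(B))_{B\in H}$ be i.i.d., equal to $1$ and to $-1$ with probability $\alpha/2$ each, and to $0$ otherwise.

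A standard normal variable exceeds $1/2$ with probability greater than $1/4$. By the central limit theorem there is a constant $k_0\ge2$, independent of $n$, with the following property. For every $k\ge k_0$, a sum of $k-1$ of the variables $\zeta$ exceeds $1+\frac12\sqrt{\alpha k}$ with probability at least $1/4$.

For $B\in H$, put $\varphi(B)=\sum_{B'\sim B}\zeta(B')$. Set $y(B)=1$ if
$$\deg(B)<k_0\qquad\text{or}\qquad\varphi(B)>\tfrac12\sqrt{\alpha\deg(B)},$$
and $y(B)=0$ otherwise. Let $(x(B))_{B\in H}$ be i.i.d. bits with density $1/4$, given $H$.

Given $H$, the law of $y$ dominates that of $x$. To see this, root each tree of the forest, and assign to each hub of degree $k\ge k_0$ a set of $k-1$ of its children. These sets are disjoint. The events that their $\zeta$-sums exceed $1+\frac12\sqrt{\alpha k}$ are therefore independent. Each has probability at least $1/4$ and forces $y=1$ at the corresponding hub.

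*Step 4: encoding.* For a ball $B$, let $F(B)$ be the nonempty set of sites at distance exactly $2$ from $B$. For $z\in\{0,1\}^H$, let $\omega(H,z)$ be the indicator of
$$\bigcup_{B\in H}B\ \cup\bigcup_{B\in H:\,z(B)=1}F(B).$$
The sets in this union are pairwise disjoint and nonadjacent. A ball of radius $1$ contained in the union must therefore lie in one of them. It cannot lie in $F(B)$, since each site of $F(B)$ has a neighbor at distance $1$ from $B$. If it lies in $B$, it equals $B$, since all balls have the same size. Thus $H$ is exactly the set of balls on which $\omega(H,z)\equiv1$, and $z$ can then be read off as well.

Let $\mu$ and $\nu$ be the laws of $\omega(H,x)$ and $\omega(H,y)$. By Step 3, $\mu\preceq\nu$. Both are factors of i.i.d. Indeed, i.i.d. uniform variables on $S$ yield i.i.d. uniform variables on $\mathcal B$, by summing modulo $1$ over the centers of each ball.

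*Step 5: the contradiction.* Suppose that $\mu\preceq_\Gamma\nu$. In a monotone coupling, every hub of the lower configuration is a hub of the upper one. The two hub sets have the same law, so they agree almost surely. After gluing in $\zeta$, we obtain an invariant triple $(H,x,\zeta)$ with $x\le y$, in which $(H,x)$ and $(H,\zeta)$ have the laws described above.

By (1), and since $\varphi(B_0)$ has conditional mean zero given $H$,
$$\mathbb E^*[x(B_0)\varphi(B_0)]=\mathbb E^*\Big[\zeta(B_0)\sum_{B\sim B_0}\big(x(B)-\tfrac14\big)\Big].\tag{15}$$

Condition on $H$ and write $k=\deg(B_0)$. If $k\ge k_0$, then $x(B_0)=1$ forces $\varphi(B_0)>\frac12\sqrt{\alpha k}$. If $k<k_0$, then $|\varphi(B_0)|\le k_0$. In both cases the conditional expectation on the left of (15) is at least
$$\tfrac18\sqrt{\alpha k}-2k_0=2^{-11}\sqrt k-2k_0 .$$
The sum on the right of (15) has conditional fourth moment at most $k^2$. By Hölder's inequality, the conditional expectation on the right is at most
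$$\alpha^{3/4}\sqrt k=2^{-12}\sqrt k.$$
Hence $\mathbb E^*\sqrt{\deg(B_0)}\le2^{13}k_0$. For large $n$ this contradicts (14). $\square$
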